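\documentclass[a4paper,11pt]{article}
\usepackage[T1]{fontenc}
\usepackage[utf8]{inputenc}
\usepackage{geometry,amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{conjecture}[theorem]{Conjecture}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\DeclareMathOperator{\mult}{mult}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\td}{td}
\DeclareMathOperator{\Aut}{Aut}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cN}{\mathcal{N}}

\title{Local positivity of nef and big line bundles on threefolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $L$ be a nef and big line bundle on an arbitrary complex projective threefold. We prove that its Seshadri constant at a very general point is at least $1$ whenever $L^3\neq 1$, as conjectured by Ein, K\"uchle and Lazarsfeld. When $L^3=1$ we prove that it is at least $4/5$.
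\end{abstract}

\section{Introduction}

Let $L$ be a nef line bundle on a complex projective variety $X$. To a smooth point $x$, Demailly \cite{Dem} attached the Seshadri constant
\[
\varepsilon(X,L;x)=\inf_{C\ni x}\frac{L\cdot C}{\mult_xC},
\]
where $C$ runs over the irreducible curves through $x$. No positive lower bound holds for all $X$, $L$ and $x$. At very general points, that is, away from countably many proper subvarieties, the following bound was proposed.

\begin{conjecture}[{\cite{EKL}, \cite[Conjecture 5.2.4]{Laz}}]\label{conj}
If $L$ is nef and big, then $\varepsilon(X,L;x)\geqslant1$ at a very general point $x$.
\end{conjecture}

Ein and Lazarsfeld \cite{EL} settled the case of surfaces. In dimension $n$, Ein, K\"uchle and Lazarsfeld \cite{EKL} obtained the bound $1/n$, later refined by Nakamaye \cite{Nak} and Balla\"y \cite{Bal}. For threefolds, the best unconditional estimate we know of is the following strict form of an inequality of Nakamaye.

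\begin{theorem}[Cascini, Nakamaye \cite{CN}]
If $L$ is ample on a smooth projective threefold $X$, then $\varepsilon(X,L;x)>\frac12$ at a very general point $x$.
\end{theorem}

Broustet reached the conjectured bound for several classes of adjoint line bundles.

\begin{theorem}[{Broustet \cite[Th\'eor\`eme 1.4]{Bro}}]\label{broustet}
Conjecture \ref{conj} holds on a threefold $X$ in each of these cases:
\begin{enumerate}
\item $X$ is smooth, $-K_X$ is nef and $L$ is ample;
\item $X$ has canonical singularities, $K_X$ is nef and $L=K_X+A$ with $A$ nef and big;
\item $X$ is smooth, $L$ and $A=L-K_X$ are ample, and $A^3>27$ (or $A^3\geqslant27$ if $X$ is not uniruled).
\end{enumerate}
\end{theorem}

H\"oring \cite{Hor} then treated nef and big divisors $K_X+A$, with $A$ nef, big and Cartier, on threefolds with $\Q$-factorial canonical singularities. In another direction, \cite[Corollary 2.2]{Bal} combined with the case of surfaces gives the conjecture on threefolds when $L^3\geqslant16$.

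We prove the conjecture in dimension $3$ for every value of the volume but one. There is no hypothesis on the canonical divisor, on the singularities or on the sections of $L$.

\begin{theorem}\label{main}
Let $X$ be a complex projective variety of dimension $3$, let $L$ be a nef and big line bundle on $X$, and let $x\in X$ be a very general point.
\begin{enumerate}
\item If $L^3\geqslant2$, then $\varepsilon(X,L;x)\geqslant1$.
\item If $L^3=1$, then $\varepsilon(X,L;x)\geqslant\frac45$.
\end{enumerate}
\end{theorem}

The first bound is optimal for each value of $L^3$, since there are threefolds of every degree covered by lines. The second falls short of the conjecture, and we do not decide whether it can always be replaced by $1$. It can when $L$ has a non-zero section \cite[Lemme 4.11]{Bro}, and in the cases of Broustet and H\"oring recalled above.

Because point 1 applies to all nef and big line bundles, it can be iterated on successive blow-ups. This gives an exact criterion, with no exceptional case.

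\begin{corollary}\label{points}
Let $L$ be nef and big on a projective threefold $X$. Let $\pi$ be the blow-up of $n$ very general points, with exceptional divisors $E_1,\dots,E_n$. Then $\pi^*L-E_1-\dots-E_n$ is nef and big if and only if $n<L^3$.
\end{corollary}

Demailly's application to adjoint linear systems takes the following form, which is optimal for the quadric.

\begin{corollary}\label{jets}
Let $L$ be nef and big on a smooth projective threefold $X$, with $L^3\geqslant2$. For every integer $s\geqslant0$, the system $|K_X+(s+3)L|$ separates $s$-jets at a general point.
\end{corollary}

The arguments of \cite{Bro,Hor} rely on effective non-vanishing to pass to a surface. We start instead from a curve $C$ with $L\cdot C<\mult_xC$. By the differentiation method of \cite{EL,EKL}, a divisor with high multiplicity at $x$ has high multiplicity along $C$. The idea of turning this into a loss of volume is due to Nakamaye \cite{Nak}, who counts jets at $x$; see also \cite{CN}. We vary the multiple of $L$ rather than the order of vanishing at $x$. The loss is then measured at the generic point of $C$, and the shape of the singularity of $C$ at $x$ plays no role. The result, Theorem \ref{volume}, bounds $L^3$ in terms of the degrees of the surfaces containing $C$. These degrees are integers, which we bound from below by deforming the surfaces.

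\section{The setting}

A resolution of singularities changes neither $L^3$ nor the Seshadri constant at a very general point. From now on $X$ is therefore a smooth complex projective threefold, $L$ is a nef and big divisor on $X$, and
\[
v=L^3.
\]
We write $\equiv$ for numerical equivalence and $t_+=\max(t,0)$.

\subsection{Divisors and volumes}

The volume of a divisor is a continuous function of its numerical class. It is invariant under birational pull-back and does not decrease when an effective divisor is added \cite[\S2.2.C]{Laz}. We use three further facts on smooth projective threefolds.

\begin{itemize}
\item \emph{Fujita approximation} \cite[Theorem 11.4.4]{Laz}. Let $G$ be a big $\Q$-divisor and $\eta>0$. On some smooth birational model, the pull-back of $G$ is numerically the sum of an ample $\Q$-divisor $A$ and an effective $\Q$-divisor, with $A^3\geqslant\vol(G)-\eta$.
\item \emph{Siu's inequality} \cite[Theorem 2.2.15 and Example 2.2.33]{Laz}. For nef $\Q$-divisors $A$ and $H$, we have $\vol(A-H)\geqslant A^3-3A^2\cdot H$.
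\item \emph{The Hodge index inequality}. For every $\Q$-divisor $M$ on $X$, we have $v\,(L\cdot M^2)\leqslant(L^2\cdot M)^2$.
\end{itemize}

\subsection{Weighted orders}

Let $r\in\{1,2\}$. Consider the local ring of $X$ at a closed point or at the generic point of a curve $C$, and choose a regular system of parameters. Give weight $r$ to the last parameter and weight $1$ to the others. The ideals generated by the monomials of weight at least $p$ define a divisorial valuation, which we call an \emph{order of type $r$}. We extend it linearly to $\Q$-divisors. The order of type $1$ is the multiplicity.

For an order $o$ of type $r$ at a closed point, the ideal $\{o\geqslant p\}$ has colength $p^3/(6r)+O(p^2)$.

An order $\omega$ of type $r$ along $C$ satisfies $\omega\leqslant r\mult_C$ on effective divisors. If $M_1$ and $M_2$ are effective $\Q$-divisors with no common component, then
\begin{equation}\label{bezout}
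\text{the coefficient of $C$ in the cycle $M_1\cdot M_2$ is at least }\ \tfrac1r\,\omega(M_1)\,\omega(M_2).
\end{equation}
For $r=1$ this is the usual bound for an intersection multiplicity. The case $r=2$ follows by adjoining a square root of the last parameter, which doubles lengths and turns $\omega$ into the multiplicity.

\subsection{Points in very general position}\label{generic}

Let $k\subset\CC$ be a countable algebraically closed field and $V$ a variety defined over $k$. A complex point $y\in V$ is \emph{$k$-generic} if it lies on no proper closed subset defined over $k$. Equivalently, its field of definition $k(y)$ has transcendence degree $\dim V$ over $k$. Any two such points are conjugate under $\Aut(\CC/k)$, and conjugation preserves intersection numbers and multiplicities. The Seshadri constant of a line bundle defined over $k$ thus takes its very general value at every $k$-generic point.

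Choose an effective $\Q$-divisor whose difference with $L$ is ample, and let $Z$ be its support. Then
\begin{equation}\label{positive}
L^{\dim V}\cdot V\geqslant1\quad\text{for every subvariety }V\not\subset Z.
\end{equation}
We fix $k$ so that $X$, $L$ and $Z$ are defined over $k$. For an effective divisor $S$, let $\td(S)$ be the transcendence degree over $k$ of the field of definition of $S$, that is, of its point in the Hilbert scheme of $X$.

We need the theorem of Ein and Lazarsfeld in the form given by Broustet.

\begin{theorem}[{\cite{EL}, \cite[Proposition 4.12]{Bro}}]\label{surfaces}
A nef and big line bundle on an integral projective surface has Seshadri constant at least $1$ at a very general point.
\end{theorem}

\section{A volume inequality}

In this section the point $x\in X$ is arbitrary.

\begin{theorem}\label{volume}
Let $C\subset X$ be an irreducible curve with $d=L\cdot C>0$. Let $o$ and $\omega$ be orders of the same type $r$, at $x$ and along $C$ respectively. Let $\alpha,\beta,\kappa$ be positive rational numbers with $r\kappa^2\leqslant vd$. Suppose that
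\begin{enumerate}
\item[(a)] $o(D)\leqslant\alpha+\beta\,\omega(D)$ for every effective $\Q$-divisor $D\equiv L$;
\item[(b)] $L^2\cdot S\geqslant\kappa\,\omega(S)$ for every prime divisor $S$.
\end{enumerate}
Then
\begin{equation}\label{key}
rv\leqslant\alpha\left(\alpha+\frac{\beta v}{\kappa}\right)\left(\alpha+\frac{r\beta\kappa}{d}\right).
\end{equation}
Moreover, if $\alpha^3<rv$, there is an effective $\Q$-divisor $D\equiv L$ with $o(D)^3>rv$.
\end{theorem}

We first isolate a calculation.

\begin{lemma}\label{calculus}
Let $\alpha>0$ and $b>c>0$. For $0\leqslant y\leqslant s\leqslant1/\alpha$, put
\begin{align*}
\varphi_s(y)&=y^2-\frac1{bc}\bigl(1-\alpha s-b(s-y)\bigr)_+^2,\\
h(s)&=\frac{\bigl((\alpha+b)s-1\bigr)_+^2}{b(b-c)}-\frac{\bigl((\alpha+c)s-1\bigr)_+^2}{c(b-c)}.
\end{align*}
Then $\varphi_s(y)\leqslant h(s)$ and $h(s)\geqslant0$. For $0<s<1/\alpha$ we have $h(s)<s^2$. Finally,
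\[
3\int_0^{1/\alpha}h(s)\,ds=\frac1{\alpha^3}-\frac1{\alpha(\alpha+b)(\alpha+c)}.
\]
\end{lemma}

\begin{proof}
Set $u=(\alpha+b)s-1$, so that $\varphi_s(y)=y^2-(by-u)_+^2/(bc)$. If $u\leqslant0$, then $\varphi_s(y)\leqslant(1-b/c)y^2\leqslant0=h(s)$.

Suppose $u>0$. Then $\varphi_s$ vanishes at $0$, increases up to $y_0=u/(b-c)$ and decreases afterwards. We have $y_0\leqslant s$ exactly when $(\alpha+c)s\leqslant1$. The maximum of $\varphi_s$ on $[0,s]$ is therefore
\[
\frac{u^2}{b(b-c)}\quad\text{if }(\alpha+c)s\leqslant1,
\qquad
s^2-\frac{(1-\alpha s)^2}{bc}\quad\text{otherwise}.
\]
In both cases it equals $h(s)$. When $s<1/\alpha$, every value of $\varphi_s$ on $[0,s]$ is less than $s^2$. This proves the inequalities. Direct integration gives
\[
3\int_0^{1/\alpha}h(s)\,ds=\frac1{\alpha^3(b-c)}\left(\frac{b^2}{\alpha+b}-\frac{c^2}{\alpha+c}\right)=\frac{\alpha(b+c)+bc}{\alpha^3(\alpha+b)(\alpha+c)},
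\]
which is the stated value.
\end{proof}

To control the growth of the volume we combine Fujita approximation with Siu's inequality, as Boucksom, Favre and Jonsson do in \cite{BFJ}.

\begin{proof}[Proof (Theorem \ref{volume})]
The hypotheses persist when $\kappa$ decreases, so by continuity we may assume $r\kappa^2<vd$. Put
\[
b=\frac{\beta v}{\kappa},\qquad c=\frac{r\beta\kappa}{d}.
\]
Then $b>c$, and we use the notation of Lemma \ref{calculus}. Let $\pi:Y\to X$ be a smooth birational model with a prime divisor $E$ whose order of vanishing is $o$. Set
\[
\Phi(s)=\vol(s\pi^*L-E).
\]
We have $\Phi(0)=0$. Counting the conditions imposed by the ideals $\{o\geqslant p\}$ gives
\begin{equation}\label{count}
\Phi(1/\alpha)\geqslant\frac v{\alpha^3}-\frac1r.
\end{equation}

We claim that, for rational numbers $0\leqslant s'<s\leqslant1/\alpha$,
\begin{equation}\label{growth}
\Phi(s)-\Phi(s')\leqslant3v\,(s-s')\,h(s).
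\end{equation}
This is clear if $\Phi(s)=0$. Otherwise fix $\eta>0$. Fujita approximation provides a smooth model $\rho:Y'\to X$ dominating $Y$ and a decomposition
\[
s\rho^*L\equiv A+N',\qquad A^3\geqslant\Phi(s)-\eta,
\]
where $A$ is ample and $N'$ is at least the pull-back of $E$. Take $p$ with $pA$ very ample and two general members $A_1,A_2\in|pA|$. Put
\[
M_i=\tfrac1p\,\rho_*A_i,\qquad N=\rho_*N'.
\]
Then $M_i+N\equiv sL$. The divisor $\rho^*(M_i+N)-(\frac1pA_i+N')$ is exceptional and numerically trivial, hence zero. It follows that $o(M_i+N)\geqslant1$.

Write $L^2\cdot M_i=vy$, so that $0\leqslant y\leqslant s$ and $L^2\cdot N=v(s-y)$. By (b) we have $\omega(N)\leqslant v(s-y)/\kappa$. Applying (a) to $(M_i+N)/s$, we obtain
\[
\beta\,\omega(M_i)\geqslant\bigl(1-\alpha s-b(s-y)\bigr)_+.
\]
The divisors $M_1$ and $M_2$ have no common component. The curve $A_1\cap A_2$ is irreducible, meets the open set where $\rho$ is an isomorphism, and does not map to $C$. By \eqref{bezout} there is thus an inequality of cycles
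\[
M_1\cdot M_2\geqslant\frac1{p^2}\,\rho_*(A_1\cap A_2)+\frac1r\,\omega(M_1)\,\omega(M_2)\,C.
\]
We intersect with $L$. Since $M_1\equiv M_2$, the Hodge index inequality gives $L\cdot M_1\cdot M_2\leqslant vy^2$. As $d/(r\beta^2)=v/(bc)$, we find
\[
A^2\cdot\rho^*L\leqslant vy^2-\frac d{r\beta^2}\bigl(1-\alpha s-b(s-y)\bigr)_+^2=v\,\varphi_s(y)\leqslant v\,h(s).
\]
Siu's inequality now yields
\[
\Phi(s')\geqslant\vol\bigl(A-(s-s')\rho^*L\bigr)\geqslant\Phi(s)-\eta-3v\,(s-s')\,h(s).
\]
Letting $\eta$ tend to $0$ proves \eqref{growth}.

Both $\Phi$ and $h$ are continuous. Summing \eqref{growth} over fine subdivisions and using \eqref{count}, we get, for every real $s_0\in[0,1/\alpha]$,
\begin{equation}\label{integrated}
\frac v{\alpha^3}-\frac1r\leqslant\Phi(s_0)+3v\int_{s_0}^{1/\alpha}h(s)\,ds.
\end{equation}
For $s_0=0$, Lemma \ref{calculus} turns this into $rv\leqslant\alpha(\alpha+b)(\alpha+c)$, which is \eqref{key}.

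If $\alpha^3<rv$, take $s_0=(rv)^{-1/3}<1/\alpha$. Since $h(s)<s^2$, the last term of \eqref{integrated} is strictly less than $v/\alpha^3-1/r$. Hence $\Phi(s_0)>0$, and $\Phi(s)>0$ for some positive rational $s<s_0$. This gives an effective $\Q$-divisor $D\equiv L$ with $o(D)\geqslant1/s>(rv)^{1/3}$.
\end{proof}

\section{Seshadri constants}

We now fix a $k$-generic point $x\in X$ and an irreducible curve $C$ through $x$, and put
\[
d=L\cdot C,\qquad m=\mult_xC,\qquad\alpha=d/m.
\]
By \eqref{positive} we have $d\geqslant1$. Deforming $C$ will provide hypothesis (a) of Theorem \ref{volume}, and deforming the surfaces that contain $C$ will provide hypothesis (b).

\subsection{Divisors of volume at least 2}

\subsubsection{Deformations of the curve}

Let $f:\widetilde C\to X$ be the normalization of $C$. The maximal ideal $\mathfrak m_x$ defines on $\widetilde C$ a divisor $\Sigma=\sum m_ip_i$ of degree $m$. Let $\cN$ be the quotient of $f^*T_X$ by the saturation of $T_{\widetilde C}$. It is a vector bundle of rank $2$. We write $\mu_{\min}(\cN)$ for the least slope of a non-zero quotient bundle of $\cN$.

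These data are defined over a finitely generated extension of $k$, so we can spread them out. We obtain, over $k$, a smooth variety $B$, a smooth projective family of curves $q:\mathcal C\to B$ with disjoint sections $\mathcal P_i$, and morphisms
\[
F:\mathcal C\to X,\qquad\xi:B\to X,
\]
such that $F=\xi\circ q$ on the subscheme $\sum m_i\mathcal P_i$. The data $(\widetilde C,p_i,f,x)$ are the fibre over a $k$-generic point $0\in B$. Put $T=T_0B$. Since $x$ is $k$-generic, $\xi$ is dominant. By generic smoothness, $d\xi:T\to T_xX$ is surjective.

Differentiating $F$ gives a linear map $\partial:T\to H^0(\widetilde C,\cN)$. Let $u_1,u_2,u_3$ be a regular system of parameters at $x$, and let $\tau$ be a local equation of $\mathcal P_i$ at $p_i$. Then
\begin{equation}\label{local}
F^*u_j=\xi^*u_j+\tau^{m_i}g_j
\end{equation}
with $g_j$ regular near $p_i$. So $\partial t$ is represented near $p_i$ by a vector field congruent, modulo $\tau^{m_i}$, to the constant field $d\xi(t)$. In particular $\partial T$ generates $\cN$ at the points $p_i$, and therefore $\mu_{\min}(\cN)\geqslant0$.

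The next lemma is a version for curves of the differentiation lemma of \cite[\S2]{EKL}.

\begin{lemma}\label{curve}
Let $0\leqslant\nu\leqslant\mu_{\min}(\cN)$. Every effective $\Q$-divisor $D$ satisfies
\[
m\mult_xD\leqslant D\cdot C+(m-\nu)\mult_CD.
\]
In particular $D\cdot C\geqslant0$.
\end{lemma}

\begin{proof}
We may assume that $D$ has integer coefficients. Put $n=\mult_xD$ and $w=\mult_CD\leqslant n$. The derivatives of order less than $w$ of a local equation of $D$ vanish on $C$. Those of order $w$ therefore define a non-zero section of $S^wf^*\Omega_X\otimes f^*\cO_X(D)$. This section lies in the subbundle $S^w\cN^*\otimes f^*\cO_X(D)$ at the general point, hence everywhere. The derivatives of order $w$ belong to $\mathfrak m_x^{n-w}$, so we obtain a non-zero map
\[
S^w\cN\longrightarrow f^*\cO_X(D)\otimes\cO_{\widetilde C}\bigl(-(n-w)\Sigma\bigr).
\]
In characteristic zero $\mu_{\min}(S^w\cN)=w\,\mu_{\min}(\cN)$. Hence $D\cdot C-(n-w)m\geqslant w\nu$.
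\end{proof}

\subsubsection{Surfaces containing the curve}

The second point below adapts the estimate of self-intersections in \cite{EL}.

\begin{lemma}\label{surface}
Suppose that $d<m$. Let $S$ be a prime divisor containing $C$, and put $w=\mult_CS$. Then
\begin{enumerate}
\item $\td(S)\geqslant2$;
\item $(L^2\cdot S)^2\geqslant v\bigl(d\,w(w-1)+1\bigr)$. In particular $L^2\cdot S\geqslant w$.
\end{enumerate}
\end{lemma}

\begin{proof}
Suppose that $S$ is defined over an algebraically closed field $k'$ of transcendence degree at most $1$ over $k$. Then $k'(x)$ has transcendence degree at least $2$ over $k'$, so $x$ is a $k'$-generic point of $S$. The line bundle $L|_S$ is nef and big by \eqref{positive}. Theorem \ref{surfaces} gives $d\geqslant m$, a contradiction. This proves point 1.

Spread out $C\subset S$ over a smooth $k$-variety $B'$. We obtain flat families $\mathcal C'\subset\mathcal S\subset X\times B'$, where $\mathcal S$ has multiplicity $w$ along $\mathcal C'$, and $C\subset S$ is the fibre over a $k$-generic point. By point 1, the image of $B'$ in the Hilbert scheme under the map defined by $\mathcal S$ has dimension at least $2$. By generic smoothness, the differential of this map at our point has as its image a subspace of $H^0(S,\cO_S(S))$ of dimension at least $2$.

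Choose a point $y\in S\setminus(C\cup Z)$ and a non-zero section $\phi$ in this subspace that vanishes at $y$. Locally, $\phi$ is the restriction to $S$ of the derivative of an equation of $\mathcal S$ in a direction of $B'$. This derivative has multiplicity at least $w-1$ along $C$. By \eqref{bezout}, the cycle of zeros of $\phi$ contains $C$ with coefficient at least $w(w-1)$. It also contains a curve through $y$, which has degree at least $1$ by \eqref{positive}. This cycle represents $S^2$, so
\[
L\cdot S^2\geqslant d\,w(w-1)+1.
\]
The Hodge index inequality gives point 2. The last assertion holds because $L^2\cdot S$ is a non-negative integer whose square exceeds $(w-1)^2$.
\end{proof}

\subsubsection{Proofs}

\begin{proof}[Proof (Theorem \ref{main}, point 1)]
Suppose that $v\geqslant2$ and $d<m$. Then $m\geqslant2$ and $\alpha\leqslant1-1/m$. We apply Theorem \ref{volume} with $r=1$ and $\beta=1$. Hypothesis (a) is Lemma \ref{curve} with $\nu=0$.

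If $d=1$, Lemma \ref{surface} allows us to take $\kappa=1$. Since $\alpha\leqslant\frac12$, inequality \eqref{key} gives $v\leqslant\frac34(v+\frac12)$. Thus $v\leqslant\frac32$, a contradiction.

If $d\geqslant2$, then $vd\geqslant4$. A prime divisor $S$ with multiplicity $w\geqslant1$ along $C$ satisfies
\[
(L^2\cdot S)^2\geqslant4w(w-1)+2>(2w-1)^2,
\]
hence $L^2\cdot S\geqslant2w$. We may therefore take $\kappa=2$, and \eqref{key} becomes
\[
v\leqslant\Bigl(\alpha+\frac v2\Bigr)\Bigl(\alpha^2+\frac2m\Bigr).
\]
Since $v\geqslant2$, the first factor is at most $v(1+\alpha)/2\leqslant v\bigl(1-\frac1{2m}\bigr)$. The second is at most $1+\frac1{m^2}\leqslant1+\frac1{2m}$. Their product is less than $v$, again a contradiction.
\end{proof}

\begin{proof}[Proof (Corollary \ref{points})]
The divisor $L_j$ obtained after the first $j$ blow-ups has cube $v-j$, so the condition is necessary. Conversely, choose $(x_1,\dots,x_n)$ to be $k$-generic in $X^n$. Then $x_{j+1}$ is generic over the algebraic closure of $k(x_1,\dots,x_j)$, over which $L_j$ is defined. If $L_j$ is nef and $j<n<v$, then $L_j^3\geqslant2$, and point 1 of Theorem \ref{main} shows that $L_{j+1}$ is nef. By induction $L_n$ is nef, and it is big because $L_n^3>0$.
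\end{proof}

\begin{proof}[Proof (Corollary \ref{jets})]
Let $\pi:Y\to X$ be the blow-up of $x$, with exceptional divisor $E$. The divisor $\pi^*L-E$ is nef and big, and
\[
\pi^*\bigl(K_X+(s+3)L\bigr)-(s+1)E=K_Y+(s+3)(\pi^*L-E).
\]
By Kawamata--Viehweg vanishing, $H^1(X,\cO_X(K_X+(s+3)L)\otimes\mathfrak m_x^{s+1})=0$. So $s$-jets are separated at $x$, and this is an open condition on the point.
\end{proof}

\subsection{Divisors of volume 1}

\subsubsection{More on the normal bundle}

We sharpen hypothesis (a) in one of two ways, according to the structure of $\cN$.

\begin{definition}
The curve $C$ is \emph{degenerate} (with respect to the chosen family) if $\cN$ has a quotient line bundle $Q$ for which the induced map $T\to H^0(\widetilde C,Q)$ has rank $1$.
\end{definition}

This rank is never $0$, because $\partial T$ generates $\cN$ at the points $p_i$.

\begin{lemma}\label{nondegenerate}
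If $C$ is not degenerate, then $\mu_{\min}(\cN)\geqslant1$. If in addition $C$ is not rational, then $\mu_{\min}(\cN)\geqslant\frac32$.
\end{lemma}

\begin{proof}
Let $\gamma$ be the gonality of $\widetilde C$. Every quotient line bundle of $\cN$ has two independent sections, hence degree at least $\gamma$.

A non-zero section in $\partial T$ spans, after saturation, a line subbundle of $\cN$. It maps to zero in the corresponding quotient, where $\partial T$ has image of dimension at least $2$. Hence $\dim\partial T\geqslant3$, and some non-zero section of $\cN$ vanishes at a point. This section spans a line subbundle of positive degree, so $\deg\cN\geqslant1+\gamma$. Therefore $\mu_{\min}(\cN)\geqslant(1+\gamma)/2$.
\end{proof}

\begin{lemma}\label{degenerate}
If $C$ is degenerate, there are orders $o$ at $x$ and $\omega$ along $C$, both of type $2$, such that every effective $\Q$-divisor $D$ satisfies
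\[
m\,o(D)\leqslant D\cdot C+m\,\omega(D).
\]
\end{lemma}

\begin{proof}
The image of $T$ in $H^0(\widetilde C,Q)$ is spanned by one section, which does not vanish at the $p_i$. Dividing the map $\cN\to Q$ by this section gives a rational section $\theta$ of $\cN^*\subset f^*\Omega_X$, regular at the $p_i$. It satisfies $\theta(\partial t)=\ell(t)$ for a non-zero linear form $\ell$ on $T$.

Write $\theta=\sum\theta_j\,du_j$ near $p_i$. By \eqref{local}, the function $\sum\theta_j\,du_j(d\xi(t))$ is congruent to the constant $\ell(t)$ modulo $\tau^{m_i}$. Hence $\ell$ factors through $d\xi$. After a linear change of the $u_j$ we have $\ell=du_3\circ d\xi$. As $d\xi$ is surjective, $\theta$ is then congruent to $du_3$ modulo $\tau^{m_i}$, for every $i$. Now $\theta$ annihilates the derivative of $f$, and each $f^*u_j$ vanishes to order at least $m_i$ at $p_i$. It follows that
\begin{equation}\label{contact}
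f^*u_3\ \text{ vanishes to order at least $2m_i$ at $p_i$.}
\end{equation}
Let $o$ be the order of type $2$ defined by $u_1,u_2,u_3$. Choose parameters $z_1,z_2$ of $\cO_{X,C}$ with $dz_2=\theta$ along $C$, and let $\omega$ be the order of type $2$ that they define.

Since $\dim\partial T\geqslant2$, there is $t_1\in\ker\ell$ with $\partial t_1\neq0$. Choose also $t_2$ with $\ell(t_2)=1$. Restrict the family to a smooth analytic surface germ in $(B,0)$, with coordinates $a_1,a_2$ whose coordinate tangent vectors at $0$ are $t_1,t_2$. Give $a_1$ weight $1$ and $a_2$ weight $2$. Near a general point of $\widetilde C$, the parts of lowest weight of $F^*z_1$ and $F^*z_2$ are
\[
c_1a_1\qquad\text{and}\qquad a_2+c_2a_1^2,
\]
where $c_1,c_2$ are local functions on $\widetilde C$ and $c_1=dz_1(\partial t_1)\neq0$. These two polynomials in $a_1,a_2$ are algebraically independent. So for $g\in\cO_{X,C}$, the weighted order of $F^*g$ in $a_1,a_2$ is $\omega(g)$.

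We may assume that $D$ has integer coefficients and is defined by a section $\sigma$. The part of lowest weight of $F^*\sigma$ is then
\[
\sum_{j+2l=\omega(D)}a_1^ja_2^l\,\sigma_{jl},
\]
where the $\sigma_{jl}$ are not all zero. Since the terms of smaller weight vanish, the $\sigma_{jl}$ do not depend on local trivializations of the family. They are global sections of $f^*\cO_X(D)$.

Near $p_i$, give $\tau$ the weight $1/m_i$. By \eqref{local}, the power series $F^*u_1$ and $F^*u_2$ in $\tau,a_1,a_2$ have weighted order at least $1$. The series $\xi^*u_3$ has order at least $2$ because $\ell(t_1)=0$, and $g_3$ has order at least $1$ by \eqref{contact}. So $F^*u_3$ has order at least $2$. Consequently $F^*\sigma$ has order at least $o(D)$, and each $\sigma_{jl}$ vanishes at $p_i$ to order at least $m_i(o(D)-\omega(D))$. Summing over $i$ for a non-zero $\sigma_{jl}$ gives the lemma.
\end{proof}

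\subsubsection{Surfaces of degree 1}

\begin{lemma}\label{planes}
Suppose that $v=1$ and $d<m$. Then every prime divisor $S$ with $\td(S)\geqslant2$ satisfies $L^2\cdot S\geqslant2$.
\end{lemma}

\begin{proof}
The divisor $S$ is not defined over $k$, so it lies in no proper closed subset defined over $k$. In particular $L^2\cdot S\geqslant1$ by \eqref{positive}. Suppose that equality holds.

Let $k'$ be the algebraic closure of the field of definition of $S$. A $k'$-generic point of $S$ is $k$-generic in $X$. Replacing $S$ by a conjugate, we may assume that this point is $x$. The field $k'(x)$ has transcendence degree at least $4$ over $k$, whereas $k(x)$ has transcendence degree $3$. Hence $S$ has infinitely many conjugates $S'$ under $\Aut(\CC/k(x))$. Each is smooth at $x$, has $L^2\cdot S'=1$, and satisfies $\varepsilon(S',L|_{S'};x)\geqslant1$ by Theorem \ref{surfaces}.

Let $D\equiv L$ be an effective $\Q$-divisor. Choosing $S'$ not contained in its support, we find
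\[
\mult_xD\leqslant\mult_x(D|_{S'})\leqslant L\cdot D\cdot S'=1.
\]
On the other hand, Lemmas \ref{curve} and \ref{surface} show that Theorem \ref{volume} applies with $r=\beta=\kappa=1$. Since $\alpha<1$, its last assertion provides such a $D$ with $\mult_xD>1$. This is a contradiction.
\end{proof}

\subsubsection{Proofs}

One case will survive the numerical estimates, and we exclude it first.

\begin{lemma}\label{cubic}
If $v=1$, then $C$ cannot be a non-degenerate rational curve with $(d,m)=(3,4)$.
\end{lemma}

\begin{proof}
Suppose that it is. By Lemma \ref{nondegenerate}, the bundle $\cN$ is ample of degree at least $2$. The saturation of $T_{\widetilde C}$ also has degree at least $2$. So $f^*T_X$ is ample and $K_X\cdot C\leqslant-4$. In particular $X$ is rationally connected and $\chi(\cO_X)=1$ \cite[IV.3]{Kol}.

Put $P(j)=\chi(\cO_X(K_X+jL))$. Then $P(0)=-1$, and $P(j)=h^0(K_X+jL)$ for $j\geqslant1$ by Kawamata--Viehweg vanishing. Since $(K_X+L)\cdot C<0$, Lemma \ref{curve} gives $P(1)=0$.

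Suppose that $P(2)\geqslant2$. Take a pencil in $|K_X+2L|$ defined over $k$, and let $D$ be its member through $x$. Every component $S$ of $D$ has $\td(S)\leqslant1$, so none contains $C$ by Lemma \ref{surface}. Then $4=m\leqslant D\cdot C\leqslant2$, which is absurd. Thus $P(2)\in\{0,1\}$.

By Riemann--Roch, the polynomial $P(j)$ begins with $\frac16j^3+\frac14(K_X\cdot L^2)j^2$. The values at $0$, $1$ and $2$ therefore give
\[
P(j)=\binom{j-1}3+P(2)\binom j2,\qquad K_X\cdot L^2=2P(2)-4.
\]
Put $M=K_X+5L$ if $P(2)=0$, and $M=K_X+3L$ if $P(2)=1$. In both cases $L^2\cdot M=1$ and $h^0(M)\geqslant3$. A $k$-generic member $D$ of $|M|$ thus has $\td(D)\geqslant2$. It has one component $S$ with $L^2\cdot S=1$. Its other components have degree zero, so they lie in $Z$ and are defined over $k$. Hence $\td(S)\geqslant2$, contrary to Lemma \ref{planes}.
\end{proof}

\begin{proof}[Proof (Theorem \ref{main}, point 2)]
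Suppose that $v=1$ and $d/m<4/5$, that is, $5d\leqslant4m-1$. Define $\kappa$ by
\[
\begin{array}{c|cccc}
d&1&2&3\text{ or }4&\geqslant5\\\hline
\kappa&1&5/4&3/2&2
\end{array}
\]
so that $\kappa^2\leqslant d$.

We first check that a prime divisor $S$ with multiplicity $w\geqslant1$ along $C$ has degree $e=L^2\cdot S\geqslant\kappa w$. For $w=1$, Lemmas \ref{surface} and \ref{planes} give $e\geqslant2$. For $w\geqslant2$ we use the inequality $e^2\geqslant dw(w-1)+1$ of Lemma \ref{surface}.
\begin{itemize}
\item If $d=1$, it gives $e\geqslant w$.
\item If $d=2$, it gives $e\geqslant3$ for $w=2$ and $e\geqslant4$ for $w=3$. For $w\geqslant4$ we have $2w(w-1)+1-\frac{25}{16}w^2=\frac1{16}(w-4)(7w-4)\geqslant0$.
\item If $d=3$ or $4$, it gives $e\geqslant3$ for $w=2$ and $e\geqslant5$ for $w=3$. For $w\geqslant4$ we have $3w(w-1)\geqslant\frac94w^2$.
\item If $d\geqslant5$, it gives $e^2>(2w-1)^2$, hence $e\geqslant2w$.
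\end{itemize}

Suppose that $C$ is not degenerate. By Lemmas \ref{curve} and \ref{nondegenerate}, Theorem \ref{volume} applies with $r=1$ and $\beta=1-\nu/m$. Here we may take $\nu=1$, and also $\nu=\frac32$ if $C$ is not rational. We obtain
\begin{equation}\label{U}
m^3\leqslant U_\nu:=\Bigl(d+\frac{m-\nu}\kappa\Bigr)\bigl(d^2+\kappa(m-\nu)\bigr).
\end{equation}
Suppose that $C$ is degenerate. We use the orders of Lemma \ref{degenerate}. Since $\omega\leqslant2\mult_C$, Theorem \ref{volume} applies with $r=2$, $\beta=1$ and $\kappa/2$ in place of $\kappa$. We obtain
\begin{equation}\label{W}
m^3\leqslant W:=\Bigl(\frac d2+\frac m\kappa\Bigr)\bigl(d^2+\kappa m\bigr).
\end{equation}
We now show that $U_1$ and $W$ are both less than $m^3$ unless $(d,m)=(3,4)$.

Let $d\geqslant5$, so that $m\geqslant7$ and $\kappa=2$. Then
\[
W\leqslant\tfrac9{10}m\bigl(\tfrac{16}{25}m^2+2m\bigr)<m^3.
\]
If $m=7$, then $d=5$ and $U_1=296<343$. If $m=8+j$ with $j\geqslant0$, the bound $d\leqslant(4m-1)/5$ gives
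\[
m^3-U_1\geqslant m^3-\frac{(13m-7)(16m^2+42m-49)}{250}=\frac{7\,(6j^3+82j^2+293j+119)}{250}>0.
\]

Let $d\leqslant4$. For fixed $d$, each factor of $U_1$ and of $W$ is an affine function of $m$ with non-negative coefficients. So $U_1/m^3$ and $W/m^3$ decrease with $m$. Leaving aside $(3,4)$, it is enough to consider the least remaining $m$ for each $d$:
\[
\begin{array}{c|cccc}
(d,m)&(1,2)&(2,3)&(3,5)&(4,6)\\\hline
U_1&4&117/5&85&517/3\\
W&15/2&527/20&319/4&150\\
m^3&8&27&125&216
\end{array}
\]
In each column $U_1$ and $W$ are less than $m^3$.

Thus $(d,m)=(3,4)$. Here $W=125/2$ and $U_{3/2}=119/2$ are both less than $64$. So $C$ is non-degenerate and rational, which Lemma \ref{cubic} excludes.
\end{proof}

\begin{remark}
The pair $(d,m)=(4,5)$ satisfies both \eqref{U} and \eqref{W}, so these inequalities cannot give more than $4/5$. What remains of Conjecture \ref{conj} in dimension $3$ is to exclude the case $L^3=1$, $\frac45\leqslant\varepsilon(X,L;x)<1$.
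\end{remark}

\end{document}
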